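\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\Qp{\overline{\mathbb Q}_p}
\def\O{\mathcal O}
\def\He{\mathcal H}
\def\GG{\mathcal G}
\def\LL{\mathcal L}
\def\GL{\mathrm{GL}}
\def\aj{\mathrm{aj}}
\def\Fr{\mathrm{Fr}}
\def\Spec{\operatorname{Spec}}
\def\ov{\overline}

\title[An arithmetic Lefschetz property]{An arithmetic Lefschetz property and the non-vanishing of Gan--Gross--Prasad cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact Shimura variety modeled on $U(n,1)$ and $Y$ a special divisor modeled on $U(n-1,1)$. We extend the automorphic Lefschetz property to degree $n=\dim Y+1$, for generic holomorphic classes, by taking cohomology over the reflex field. For every $n$ and every generic representation $\pi$ which contributes holomorphic $n$-forms to $X$, this gives infinitely many $\sigma$ of fixed tame level such that the Gan--Gross--Prasad cycle of $\pi\times\sigma$ has non-zero $p$-adic Abel--Jacobi image.
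\end{abstract}
\maketitle

\section{Introduction}

Let $F\neq\Q$ be a totally real field, $E\subset\C$ a CM quadratic extension of $F$, and $n\geq1$. Let $W$ be a hermitian space of dimension $n$ over $E$, of signature $(n-1,1)$ at the given real place of $F$ and positive definite at the others. Put $V=W\oplus Eu$ with $(u,u)=1$. Let $H\subset G$ be the unitary groups of $W$ and $V$, viewed over $\Q$. Their Shimura varieties $Y_{K'}$ and $X_K$ \cite[\S27]{GGP} are smooth and projective over $E$, and are uniformized by the complex balls of dimension $n-1$ and $n$. All levels are assumed neat. For $g\in G(\A_f)$ there is a finite morphism
\[
j_g:Y_{K(g)}\to X_K,\qquad [z,h]\mapsto[z,hg],\qquad K(g)=H(\A_f)\cap gKg^{-1}.
\]
We put $j=j_1$. The cohomology of $X$ or $Y$ means the direct limit over all levels, and a bar denotes base change to an algebraic closure.

Automorphic Lefschetz properties say that the maps $j_g$, taken together, behave like a hyperplane section. Venkataramana \cite{V} proved the conjecture of Harris and Li \cite{HL} that $\prod_gj_g^*$ is injective on $H^i(\ov X)$ for $i\leq n-1$. Bergeron \cite{B} formulated general conjectures for restrictions and direct images, and Cossutta \cite{C} proved a case of them in the $L^2$-cohomology of a tube around the subvariety. For our pair, Cossutta's theorem concerns the classes on $Y$ of degree at most $n-2$. These statements all stop short of the middle degree, which carries the tempered automorphic forms. Over $\C$ this cannot be avoided, because a holomorphic $n$-form vanishes on every divisor. We shall see that over $E$ the divisors do detect such forms.

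Fix a prime $p$ and an isomorphism $\C\simeq\Qp$. \emph{We assume throughout that the resulting $p$-adic place $v$ of $F$ splits in $E$.} Matsushima's formula gives
\[
H^i(\ov X,\Qp)=\bigoplus_\pi\pi\otimes M^i(\pi),\qquad H^i(\ov Y,\Qp)=\bigoplus_\sigma\sigma\otimes M^i(\sigma).
\]
Here $\pi$ and $\sigma$ are irreducible representations of $G(\A_f)$ and $H(\A_f)$, and the $M^i$ are finite-dimensional representations of $\mathrm{Gal}(\ov E/E)$. We call $\pi$ \emph{holomorphic} if it occurs in $H^0(X_\C,\Omega^n)$. We call it \emph{generic} if $\pi_w$ has a Whittaker model for almost all places $w$ split in $E$. We call $\pi$ or $\sigma$ \emph{concentrated} if it occurs only in the middle degree, and we then write $M(\pi)=M^n(\pi)$ and $M(\sigma)=M^{n-1}(\sigma)$.

For a $p$-adic Galois representation $\rho$, let $H^i(X,\rho)$ be continuous \'etale cohomology over $E$ \cite{J}. The canonical bundle is ample and invariant under $G(\A_f)$. So Deligne's canonical splitting \cite{D} gives an equivariant decomposition
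\begin{equation}\label{dec}
H^i(X,\rho)=\bigoplus_\pi\bigoplus_{a+b=i}\pi\otimes H^a(E,\rho\otimes M^b(\pi)),
\end{equation}
and similarly for $Y$. If $\pi$ is concentrated, a vector $\varphi\in\pi$ defines a class
\[
\xi_\varphi=\varphi\otimes\mathrm{id}\in H^n(X,M(\pi)^\vee).
\]
If $\sigma$ is also concentrated, the $\sigma$-component of $j^*\xi_\varphi$ defines an $H(\A_f)$-equivariant map
\[
c_{\pi,\sigma}:\pi\to\sigma\otimes H^1(E,M(\pi)^\vee\otimes M(\sigma)).
\]

\begin{rema}\label{cycle}
This map is the $p$-adic Abel--Jacobi image of the Gan--Gross--Prasad cycle. Indeed, let $\Delta\subset Y_{K'}\times X_K$ be the graph of $j$. Let $e$ be any Hecke operator which acts on the geometric cohomology of the product as the projector on the $\sigma\otimes\pi^\vee$-isotypic part. This part lies in degree $2n-1$, so $e\Delta$ is homologically trivial. By Poincar\'e duality, the continuous class of $\Delta$ is the morphism $j^*:R\Gamma(\ov X_K)\to R\Gamma(\ov Y_{K'})$ in the derived category of Galois modules. Taking isotypic parts, the Abel--Jacobi image of $e\Delta$ is, up to sign, the restriction of $c_{\pi,\sigma}$ to $\pi^K$.
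\end{rema}

Here is our main result.

\begin{theo}\label{main}
Let $\pi$ be holomorphic and generic. Then $\pi$ is concentrated and the map
\[
\pi\to\prod_{g\in G(F_v)}H^n(Y,M(\pi)^\vee),\qquad\varphi\mapsto(j^*\xi_{g\varphi})_g,
\]
is injective. More precisely, let $\varphi\neq0$, and let $\Sigma(\varphi)$ be the set of concentrated $\sigma$ such that $c_{\pi,\sigma}(g\varphi)\neq0$ for some $g\in G(F_v)$. Then:
\begin{itemize}
\item the set $\Sigma(\varphi)$ is infinite;
\item for almost all primes $q$ that split completely in $E$, and every place $w\mid q$ of $F$, the Satake parameters at $w$ of the $\sigma\in\Sigma(\varphi)$ are Zariski dense in the space of all Satake parameters of $\GL_n$.
\end{itemize}
\end{theo}

\begin{coro}\label{cor}
Let $\pi$ be holomorphic and generic. There are infinitely many $\sigma$ for which the Gan--Gross--Prasad cycle has non-zero $p$-adic Abel--Jacobi image, and is therefore non-zero in the Chow group with coefficients in $\Qp$. One can impose either of the following conditions on $\sigma$:
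\begin{itemize}
\item it has vectors fixed by $K^v\cap H(\A_f^v)$, where $K^v$ is any given level away from $v$ with $\pi^{K^v}\neq0$;
\item it lies in prescribed Bernstein components, for example supercuspidal ones, at finitely many split places different from $v$ at which $\pi$ is generic.
\end{itemize}
\end{coro}

\begin{rema}
A representation is generic as soon as its base change to $\GL_{n+1}$ is cuspidal, or an isobaric sum of unitary cuspidal representations. We need no ordinarity, no condition on the level or on the image of Galois, and no conjectural description of $M(\pi)$ and $M(\sigma)$. By \cite{NN}, the classes obtained lie in the Bloch--Kato Selmer group $H^1_g$. This group equals $H^1_f$ when $M(\pi)^\vee\otimes M(\sigma)$ satisfies the weight-monodromy conjecture.
\end{rema}

We reduce theorem \ref{main} to an integral statement in which no automorphic representation appears. Let $\Lambda$ be the ring of integers of a finite extension of $\Q_p$. Let $T$ be a free $\Lambda$-module of finite rank with a continuous Galois action.

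\begin{defi}
Let $Z$ be a smooth proper variety over a field $k$ of characteristic zero and $\eta\in H^n(Z,T)$. The \emph{geometric part} of $\eta$ is its image in $H^n(\ov Z,T)$. If it is zero, the Hochschild--Serre spectral sequence gives a class $\aj(\eta)\in H^1(k,H^{n-1}(\ov Z,T))$. We say that $\eta$ is \emph{negligible} if its geometric part is zero and $\aj(\eta)$ vanishes in $H^1(k,H^{n-1}(\ov Z,T)/\mathrm{torsion})$.
\end{defi}

This property is preserved by pull-back and by extension of $k$.

Let $C$ be the completion of $\Qp$. Let $\mu:T\to\O_C(n)$ be a $\Lambda$-linear map that commutes with an open subgroup of the inertia group at the chosen $p$-adic place. For $\xi\in H^n(X_K,T)$, applying $\mu$ to the geometric part gives an element of $H^n(\ov X_K,\Q_p)\otimes C(n)$. Let
\[
\omega(\xi,\mu)\in H^0(X_{K,C},\Omega^n)
\]
be its projection under the Hodge--Tate decomposition.

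\begin{theo}\label{integral}
If $\omega(\xi,\mu)\neq0$, there exists $g\in G(F_v)$ such that $j_g^*\xi\in H^n(Y_{K(g)},T)$ is not negligible.
\end{theo}

For $n=1$ the cycles are Heegner points, and finer non-vanishing results are due to Nekov\'a\v r and Schappacher \cite{NS} and to Cornut and Vatsal \cite{CV}. Xue \cite{X} related some endoscopic cases with $n=2$ to the Gross--Zagier formula. For the analogous cycles on triple products of curves there is the reciprocity law of Darmon and Rotger \cite{DR}. For general $n$, the non-vanishing of $c_{\pi,\sigma}$ is the hypothesis of the Selmer rank one theorems of Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ} and of Lai and Skinner \cite{LS}. Disegni and Zhang \cite{DZ} deduce it, under further assumptions, from the existence of a simple zero of a $p$-adic $L$-function. We know of no earlier unconditional non-vanishing result for $n\geq3$.

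The proof has two steps. First, Serre--Tate theory provides a $p$-adic polydisc in $X$ in which $Y$ has equation $z_n=0$. It takes the place of the tube of \cite{B,C}. The slices $z_n=a$, where $a$ is a torsion point of a formal group, lie in Hecke translates of $Y$. Since $a$ is highly ramified, its differential $da$ over the base ring has large order. So the slice has an extra, arithmetic, tangent direction, and an $n$-form does not vanish on it. This proves theorem \ref{integral}. Second, the congruence relation gives a single Hecke operator of $H$ which makes all torsion classes negligible, on all these translates at once.

The idea of showing that a class has large order and then bounding the torsion comes from Bloch \cite{Bl} and Schoen \cite{Sc}; see also \cite{BDLP}. Our local computation is a coarse form of Fontaine's integration \cite{Fo} and of Kato's explicit reciprocity law \cite{Ka}. The congruence relation was applied to the torsion cohomology of unitary Shimura varieties in \cite{EG}.

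Section \ref{rep} collects the facts we need on representations of $\GL_m$ and of local Galois groups, and section \ref{geo} proves the theorems. The method does not allow one to fix $\sigma$, even up to twist. So for $n\geq2$ it does not prove the analogue of Mazur's conjecture for the anticyclotomic twists of a given pair. We treat only constant coefficients.

\section{Representation theory}\label{rep}

\subsection{Unramified representations}

Let $q\neq p$ be a prime. Let $\He_m$ be the spherical Hecke algebra of $\GL_m(\Q_q)$ with coefficients in $\Lambda$. Let $\theta_i\in\He_m$ be the double coset of the diagonal matrix with $i$ entries $q$ and $m-i$ entries $1$. The Satake isomorphism identifies $\He_m$ with the domain $\Lambda[x_1^{\pm1},\dots,x_m^{\pm1}]^{S_m}$, in such a way that
\[
Q_m(U):=\sum_{i=0}^m(-1)^iq^{i(i-1)/2}\theta_iU^{m-i}=\prod_{i=1}^m(U-x_i).
\]
Put $\delta_m=\prod_{i\neq l}(x_i-qx_l)\in\He_m$. An irreducible unramified representation is generic if and only if the eigenvalue of $\delta_m$ on it is non-zero \cite{Z}.

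\begin{lemm}\label{free}
Let $\varphi$ be a non-zero spherical vector in an irreducible generic representation of $\GL_{n+1}(\Q_q)$. Then $t\varphi\neq0$ for every non-zero $t\in\He_n$.
\end{lemm}

\begin{proof}
We work over $\C$. Let $\mathcal W$ be the Whittaker function of $\varphi$. For a Satake parameter $x$ of $\GL_n$, let $\mathcal W_x$ be the normalized spherical Whittaker function for the opposite additive character. For $x$ in a non-empty open subset of $(\C^\times)^n$, the integral
\[
I_x(\mathcal W)=\int_{N_n\backslash\GL_n(\Q_q)}\mathcal W(\mathrm{diag}(h,1))\,\mathcal W_x(h)\,dh
\]
converges absolutely, and so do the corresponding integrals for the translates of $\mathcal W$. It is a value of the local Rankin--Selberg $L$-factor \cite{JS}, hence is non-zero. A change of variable gives $I_x(t\mathcal W)=\check t(x)I_x(\mathcal W)$, where $\check t(h)=t(h^{-1})$. If $t\varphi=0$, the Laurent polynomial $\check t$ vanishes on an open set, so $t=0$.
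\end{proof}

\subsection{Some results of Tate and Fontaine}

From now on $k\subset C$ is a finite extension of the completed maximal unramified extension $\breve\Q_p$ of $\Q_p$. Let $\Gamma_k=\mathrm{Gal}(\bar k/k)$ and $\Omega=\Omega^1_{\O_{\bar k}/\O_k}$. Let $V_p\Omega$ be the inverse limit of $\Omega$ under multiplication by $p$, indexed by $m\geq0$.

\begin{theo}[\cite{T}, \cite{Fo}]\label{TF}
The following statements hold.
\begin{itemize}
\item $C^{\Gamma_k}=k$, and $H^a(\Gamma_k,C(i))=0$ for all $a\geq0$ and $i\neq0$.
\item The map $\O_C(1)\to V_p\Omega$ given by $b\otimes(\zeta_{p^m})_m\mapsto(b\,d\log\zeta_{p^m})_m$ extends to an equivariant isomorphism $C(1)\simeq V_p\Omega$.
\item If $\O_{k(a)}=\O_k[a]$, the annihilator of $da\in\Omega$ is generated by the different of $k(a)/k$.
\end{itemize}
\end{theo}

Fix $a$ and $i\neq0$. The open mapping theorem, applied to continuous cochains, shows that $H^a(\Gamma_k,\O_C(i))$ is killed by a power of $p$. Hence
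\begin{equation}\label{bounded}
H^a(\Gamma_k,\O_C/p^N(i))\text{ is killed by a power of $p$ independent of }N.
\end{equation}

\begin{lemm}\label{kummer}
Let $k'/k$ be finite, $b\in\O_{k'}$ and $y\in\O_{k'}^\times$. Let $\kappa(y)\in H^1(\Gamma_{k'},\Z_p(1))$ be the Kummer class of $y$. If $b\,\kappa(y)$ vanishes in $H^1(\Gamma_{k'},\O_C/p^N(1))$ for all $N$, then $b\,dy=0$ in $\Omega$.
\end{lemm}

\begin{proof}
The class $b\,\kappa(y)\in H^1(\Gamma_{k'},\O_C(1))$ is divisible by every power of $p$. This group has finite exponent, so the class is zero. Choose compatible $p^m$-th roots $y_m$ of $y$ and put $\ell=(d\log y_m)_m\in V_p\Omega$. The cocycle $\gamma\mapsto\gamma\ell-\ell$ is the Kummer cocycle. So there is $x\in\O_C(1)$ such that $b\ell-x$ is invariant under $\Gamma_{k'}$. As $C(1)^{\Gamma_{k'}}=0$, we get $b\ell=x$. The component $m=0$ of this equality is $b\,d\log y=0$.
\end{proof}

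Let $\O_v$ be the ring of integers of $F_v$, $\varpi$ a uniformizer, and $\LL$ a Lubin--Tate formal $\O_v$-module law over $\O_v$.

\begin{lemm}\label{torsion}
Suppose that $k\supset F_v$, and let $\Phi\in\O_k[[z]]$ be non-zero. Then $\Phi(a)\,da\neq0$ for all but finitely many torsion points $a$ of $\LL$.
\end{lemm}

\begin{proof}
Put $k_0=F_v\breve\Q_p$ and let $a$ have exact order $\varpi^m$. Then $a$ is a uniformizer of $k_0(a)$. When $m\to\infty$, the valuation of $a$ tends to $0$, and the valuation of the different of $k_0(a)/k_0$ tends to infinity. The kernel of $\Omega^1_{\O_{\bar k}/\O_{k_0}}\to\Omega$ is killed by the different of $k/k_0$. By theorem \ref{TF}, the valuation of the annihilator of $da\in\Omega$ therefore tends to infinity. By Weierstrass preparation, the valuation of $\Phi(a)$ stays bounded for large $m$.
\end{proof}

\section{Geometry}\label{geo}

\subsection{The congruence relation}

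We use the moduli interpretation of \cite[\S3]{RSZ}. Choose a CM type of $E$ containing the given embedding. It defines a Shimura variety $S$ of dimension zero over a field $E^\sharp$ lying between $E$ and its Galois closure. The product $S\times_EX_K$ is of PEL type. Its points consist of a point of $S$, which gives a polarized abelian scheme $A_0$ with complex multiplication by $E$, together with a triple $(A,\lambda,\alpha K)$ up to quasi-isogeny, where:
\begin{itemize}
\item $(A,\lambda)$ is a polarized abelian scheme with a compatible action of $E$;
\item the type of $A$ is $n+1$ times the CM type of $A_0$, except that one occurrence of the embedding above the given real place is replaced by its conjugate;
\item $\alpha K$ is a monodromy-invariant $K$-orbit of isometries from $V\otimes\A_f$ to $\mathrm{Hom}_E(\widehat VA_0,\widehat VA)$, where $\widehat V$ is the rational adelic Tate module.
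\end{itemize}
The group $G(\A_f)$ acts on $\alpha$. The same description holds for $Y$, and $j$ is given by $A^\flat\mapsto A^\flat\times A_0$.

Let $q\neq p$ be a prime that splits completely in $E$. Let $w\mid q$ be a place of $F$, and $\Fr$ a geometric Frobenius element at a place of $E$ above $w$. Call a level \emph{good} if it is the product of a hyperspecial subgroup at $q$ and a subgroup away from $q$. There are two natural identifications of the unitary group at $w$ with a general linear group, exchanged by transpose-inverse. We use the one for which $\theta_i$ has the modular description given in the proof below.

The next statement is essentially Wedhorn's theorem \cite{W}. We recall the argument, because we need it for torsion classes.

\begin{prop}\label{ES}
Let $(Z,m)$ be $(X_K,n+1)$ or $(Y_{K'},n)$, with a good level. Then $Q_m(\Fr)=0$ on $H^*(\ov Z,\Lambda)$.
\end{prop}

\begin{proof}
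Take $S$ of good level. The prime $q$ splits completely in $E^\sharp$. At a place above the chosen one, $S\times_EZ$ has a smooth model $\mathcal Z$ over $\Z_q$ \cite[\S4.1]{RSZ}. It is projective, since the hermitian space is definite at some real place \cite[\S5.3.3]{La}. The $q$-divisible group of $A$ splits according to the places of $E$. One factor $\GG$ above $w$ has dimension $1$ and height $m$, the other is its dual, and the remaining factors are \'etale or multiplicative.

The operator $\theta_i$ is the correspondence which divides $\GG$ by a subgroup of $\GG[q]$ of order $q^i$, and modifies the dual factor dually. The scheme of these subgroups is proper over $\mathcal Z$. It is quasi-finite because $\GG$ has dimension one, and it is flat over the ordinary locus. Hence $\theta_i$ specializes to a cycle on the square of the special fibre, all of whose components are finite and dominant over a component of the first factor. Such a cycle is determined by its effect on the geometric points of the ordinary locus, which is dense.

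At such a point $\GG\simeq\mu_{q^\infty}\times(\Q_q/\Z_q)^{m-1}$. Let $\phi$ be division by the Frobenius kernel of $\GG$. Let $s_i$ be the sum of the divisions by the \'etale subgroups of $\GG[q]$ of order $q^i$, with $s_{-1}=s_m=0$. Counting the subgroups in a lift to characteristic zero gives $\theta_i=\phi s_{i-1}+q^is_i$. Therefore
\[
Q_m(\phi)=\sum_{i=0}^m(-1)^i\left(q^{i(i-1)/2}s_{i-1}\phi^{m-i+1}+q^{i(i+1)/2}s_i\phi^{m-i}\right)=0.
\]
This is an equality of cycles with integer coefficients, so it holds on cohomology with coefficients in $\Lambda$.

Finally, $\phi$ differs from the Frobenius morphism by the operation of tensoring both $A_0$ and $A$ with a fractional ideal of $E$. This operation acts only on the factor $S$. So $\phi$ acts as $\Fr$ on $H^*(\ov Z,\Lambda)$, which embeds by pull-back in the geometric cohomology of $S\times_EZ$.
\end{proof}

\begin{coro}\label{conc}
Let $\tau$ be an irreducible representation which occurs in the cohomology of $\ov X$ or $\ov Y$ at a good level. If the eigenvalue of $\delta_m$ on $\tau_w$ is non-zero, then $\tau$ is concentrated.
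\end{coro}

\begin{proof}
Otherwise, by the hard Lefschetz theorem, the Lefschetz operator $M^i(\tau)\to M^{i+2}(\tau)(1)$ is non-zero for some $i$. Then $\Fr$ has two eigenvalues $x$ and $qx$ on $\bigoplus_iM^i(\tau)$. Both are roots of the specialization of $Q_m$ at $\tau_w$, so $\delta_m$ vanishes on $\tau_w$.
\end{proof}

\begin{coro}\label{kill}
There is a non-zero $t_0\in\He_n$, depending only on $T$ and $\Fr$, with the following property. For every good level $K'$ and every torsion class $\eta\in H^n(Y_{K'},T)$, the class $t_0\eta$ is negligible.
\end{coro}

\begin{proof}
Let $P$ be the characteristic polynomial of $\Fr^{-1}$ on $T$. Put $t_1=\prod_iP(x_i)\in\He_n$. This element is non-zero, and up to sign it is the resultant of $P$ and $Q_n$.

Let $B$ be $H^i(\ov Y_{K'},\Lambda)$ or its tensor product with $\Q_p/\Z_p$. A Galois-invariant element of $T\otimes_\Lambda B$ is killed by $P(1\otimes\Fr)$, by the Cayley--Hamilton theorem. It is killed by $Q_n(1\otimes\Fr)$, by proposition \ref{ES}. Hence it is killed by $t_1$.

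In particular $t_1\eta$ has zero geometric part. Put $B'=H^{n-1}(\ov Y_{K'},T)/\mathrm{torsion}$. The image of $\aj(t_1\eta)$ in $H^1(E,B')$ is torsion. So it comes from $H^0(E,B'\otimes\Q_p/\Z_p)$, which is killed by $t_1$. Thus $t_0=t_1^2$ has the required property.
\end{proof}

\subsection{Slices of a polydisc}

Let $R=\O_k[[z_1,\dots,z_d]]$, with its \emph{$p$-adic} topology. Then $D=\mathrm{Spa}(R[1/p],R)$ is a quasi-compact noetherian adic space. We use its pro-\'etale site and the sheaf $\widehat\O^+=\varprojlim\O^+/p^N$ of \cite{S1}. Let $\ov D$ be the pro-\'etale cover obtained by extending scalars to $\bar k$.

The ring $R$ is the completion of a free $\O_k$-module. So $R_C=\O_C\widehat\otimes_{\O_k}R$ is torsion-free, its $\Gamma_k$-invariants are $R$, and the Galois module $R_C/p^N$ is a direct sum of copies of $\O_C/p^N$. Let $\kappa_i\in H^1(D,\Z_p(1))$ be the Kummer class of $1+z_i$. For $J\subset\{1,\dots,d\}$, let $\kappa_J$ be the cup product of the $\kappa_i$ with $i\in J$.

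The following is Faltings' standard computation; compare \cite[Lemma 5.5]{S1}.

\begin{lemm}\label{almost}
The kernel and cokernel of the $\Gamma_k$-equivariant map
\[
\bigoplus_{|J|=b}R_C\to H^b(\ov D,\widehat\O^+(b)),\qquad(h_J)\mapsto\sum_Jh_J\kappa_J,
\]
are killed by $p^2$. The same holds with $R_C/p^N$ and $\O^+/p^N$.
\end{lemm}

\begin{proof}
Adjoin all $p$-power roots of the $1+z_i$. This gives a $\Z_p(1)^d$-torsor over $\ov D$, whose completed ring of integral functions is
\[
R_\infty=\widehat\bigoplus_{e\in(\Z[1/p]\cap[0,1))^d}R_C\,(1+z)^e.
\]
The ring $R_\infty/p$ is the tensor product, over $\ov{\mathbb F}_p$, of $\O_C/p$ and the perfection of $\ov{\mathbb F}_p[[z_1,\dots,z_d]]$. So the cover is affinoid perfectoid. By \cite[Lemma 4.10]{S1} and the Cartan--Leray spectral sequence, the map from $H^b(\Z_p(1)^d,R_\infty)$ to $H^b(\ov D,\widehat\O^+)$ has kernel and cokernel killed by the maximal ideal of $\O_C$.

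The summand $e=0$ has trivial action and gives the source of our map. On each other summand, an element of the standard basis of $\Z_p(1)^d$ acts by a non-trivial root of unity of $p$-power order. So the cohomology of the complement of the summand $e=0$ is killed by $p$. The proof modulo $p^N$ is the same.
\end{proof}

Now take $d=n$. For $a\in\bar k$ with $|a|<1$, put $R_a=\O_{k(a)}[[z_1,\dots,z_{n-1}]]$. The \emph{slice} $z_n=a$ is the morphism $\Spec R_a[1/p]\to\Spec R[1/p]$ given by $z_n\mapsto a$.

\begin{prop}\label{local}
Let $Z$ be a smooth proper $k$-variety of dimension $n$, and $f:\Spec R[1/p]\to Z$ a $k$-morphism whose differential at the origin is bijective. Let $\xi\in H^n(Z,T)$ and let $\mu:T\to\O_C(n)$ be $\Gamma_k$-equivariant. Assume that $\omega(\xi,\mu)$ is non-zero on the component containing $f(0)$.

Then there is a non-zero $\Phi\in\O_k[[z]]$ with the following property. Suppose that the restriction of $f$ to the slice $z_n=a$ factors, over $k(a)$, through a smooth proper variety $Z'$ on which $\xi$ becomes negligible. Then $\Phi(a)\,da=0$.
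\end{prop}

\begin{proof}
Let $x=\mu(f^*\xi)\in H^n(D,\widehat\O^+(n))$, and let $\bar x$ be its restriction to $\ov D$.

\emph{The class on the polydisc.} By lemma \ref{almost}, there is a unique $\Psi\in R_C$ such that $p^2\bar x=\Psi\kappa_1\cdots\kappa_n$. By uniqueness $\Psi$ is invariant under $\Gamma_k$, so $\Psi\in R$.

We claim that $\Psi\neq0$. For a smooth rigid space $U$ over $k$ there is a functorial edge map $H^n(U_C,\widehat\O(n))\to H^0(U_C,\Omega^n)$. For proper $U$ it is the Hodge--Tate projection \cite[\S3.3]{S2}. Take for $U$ the closed polydisc $|z_i|\leq|p|$, which maps to $D$ and to the analytification of $Z$. The edge map sends $\bar x|_U$ to $f^*\omega(\xi,\mu)$, which is non-zero by our assumptions. So $\bar x$ is not torsion, and the claim follows.

By the Hochschild--Serre spectral sequence, the kernel of
\[
H^n(D,\O^+/p^N(n))\to H^n(\ov D,\O^+/p^N(n))
\]
is filtered by subquotients of the groups $H^{n-b}(\Gamma_k,H^b(\ov D,\O^+/p^N(n)))$ with $b<n$. Up to a kernel and a cokernel killed by $p^2$, the coefficient module is a direct sum of copies of $\O_C/p^N(n-b)$. By (\ref{bounded}), the kernel in question is killed by $p^c$ for some $c$ independent of $N$. Thus, for all $N$,
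\begin{equation}\label{disc}
p^{c+2}x=p^c\,\Psi\kappa_1\cdots\kappa_n\quad\text{in }H^n(D,\O^+/p^N(n)).
\end{equation}
Choose a monomial in $z_1,\dots,z_{n-1}$ whose coefficient $\Psi_0(z_n)$ in $\Psi$ is non-zero. Put $\Phi=p^{c+4}\Psi_0$.

\emph{Restriction to a slice.} Let $k'=k(a)$ and $D_a=\mathrm{Spa}(R_a[1/p],R_a)$. On $D_a$, the class $\kappa_n$ becomes $\kappa(1+a)$, which comes from $H^1(\Gamma_{k'},\Z_p(1))$. The Hochschild--Serre spectral sequence of $D_a$ is a module over the cohomology of $\Gamma_{k'}$. So (\ref{disc}) shows that $p^{c+2}x|_{D_a}$ has zero geometric part modulo $p^N$, and that
\begin{equation}\label{slice}
\aj(p^{c+2}x|_{D_a})=\pm p^c\,\kappa(1+a)\cup\big(\Psi(z_1,\dots,z_{n-1},a)\,\kappa_1\cdots\kappa_{n-1}\big)
\end{equation}
in $H^1(\Gamma_{k'},H^{n-1}(\ov D_a,\O^+/p^N(n)))$.

Define a map
\[
\beta_N:H^{n-1}(\ov D_a,\O^+/p^N(n-1))\to\O_C/p^N
\]
as follows. Given $y$, write $p^2y=h\kappa_1\cdots\kappa_{n-1}$, and let $\beta_N(y)$ be $p^2$ times the coefficient of the chosen monomial in $h$. By lemma \ref{almost} for $D_a$, these maps are well defined, $\Gamma_{k'}$-equivariant and compatible when $N$ varies. The twist $\beta_N(1)$ sends the right side of (\ref{slice}) to
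\[
\pm\Phi(a)\,\kappa(1+a)\in H^1(\Gamma_{k'},\O_C/p^N(1)).
\]

\emph{Conclusion.} Suppose that the slice factors through $Z'$ as in the statement. Compose pull-back to $\ov D_a$ with $\mu$ and $\beta_N(1)$, and pass to the limit over $N$. This gives a $\Z_p$-linear equivariant map
\[
\beta:H^{n-1}(\ov{Z'},T)\to\O_C(1).
\]
It kills the torsion submodule, because its target is torsion-free. As $\xi|_{Z'}$ is negligible, $\beta_*\aj(\xi|_{Z'})=0$. By functoriality of the spectral sequence, $\beta_N(1)$ therefore kills the left side of (\ref{slice}). So $\Phi(a)\kappa(1+a)$ vanishes modulo every $p^N$, and lemma \ref{kummer} gives $\Phi(a)\,da=0$.
\end{proof}

\subsection{Serre--Tate coordinates}

\begin{prop}\label{chart}
Let $X^\circ$ be a connected component of $\ov X_K$. For $k$ large enough there is a $k$-morphism $f:\Spec R[1/p]\to X_{K,k}$ such that:
\begin{itemize}
\item $f(0)\in X^\circ$, and the differential of $f$ at $0$ is bijective;
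\item for every torsion point $a$ of $\LL$, the restriction of $f$ to the slice $z_n=a$ factors over $k(a)$ through $j_g:Y_{K(g)}\to X_K$, for some $g\in G(F_v)$.
\end{itemize}
\end{prop}

\begin{proof}
Since $v$ splits, we can choose the CM type so that all its elements inducing $v$ on $F$ induce the same place of $E$. Then $A_0[\mathfrak p^\infty]$ is \'etale for one of the two places $\mathfrak p$ above $v$.

\emph{The origin.} By strong approximation, the components of $\ov X_K$ are distinguished by the determinant. Moreover $\det H(\A_f)=\det G(\A_f)$. So $X^\circ$ contains the image under $j$ of a special point of $Y$ attached to an orthogonal basis of $W$. Lift this point to $S\times_EY$. Its image in $S\times_EX_K$ corresponds to a product of polarized CM abelian varieties
\[
A=A_1\times B_1\times\dots\times B_n,\qquad B_n=A_0,
\]
where the $B_i$ have the CM type of $A_0$. The level structure is represented by an isometry $\alpha=\alpha^\flat\oplus\mathrm{id}$ compatible with $V=W\oplus Eu$.

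Take $k$ so large that this point is $k$-rational and all the factors have good reduction. After replacing the factors by isogenous ones, we may assume that $\O_E$ acts on each of them, and that $\lambda$ identifies $A[\bar{\mathfrak p}^\infty]$ with the dual of $A[\mathfrak p^\infty]$. The residue field of $k$ is algebraically closed, so over $\O_k$ we have
\[
A_1[\mathfrak p^\infty]\simeq\LL,\qquad B_i[\mathfrak p^\infty]\simeq F_v/\O_v.
\]
The Tate modules define a lattice in $V_v$. Choose $r$ such that $K$ contains the principal congruence subgroup $K_v(r)\subset G(F_v)$ of level $\varpi^r$ of this lattice.

\emph{The family.} Over an artinian local $\O_k$-algebra with maximal ideal $\mathfrak m$, the extensions of $F_v/\O_v$ by $\LL$ are classified by $\LL(\mathfrak m)$ \cite[\S4]{Dr}. Passing to the limit, let $\GG$ be the extension of $(F_v/\O_v)^n$ by $\LL$ over $R$ with class
\[
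([\varpi^r]z_1,\dots,[\varpi^r]z_n).
\]
Consider the product of $\GG$, its dual, and the constant groups $A[v'^\infty]$ for the other places $v'\mid p$ of $F$. By the Serre--Tate theorem \cite{Kz}, it is the $p$-divisible group of a formal abelian scheme with an action of $\O_E$, to which a multiple of $\lambda$ lifts. This formal scheme algebraizes to an abelian scheme $\mathbf A$ over $R$, with fibre $A$ at the origin.

The torsion of $\mathbf A$ prime to $v$ is pulled back from $\O_k$. So is $\GG[\varpi^r]$, because the class of $\GG$ is divisible by $\varpi^r$. Hence the monodromy of $\mathbf A$ over $R[1/p]$, read through $\alpha$, agrees modulo $K_v(r)$ with that of the constant family. It therefore lies in $K$. So $\alpha K$ extends to a level structure, and we obtain $f$.

Suppose that a tangent vector $(c_i)$ lies in the kernel of the differential of $f$. We may assume $c_i\in\O_k$. The deformation of $A$ over $\O_k[\varepsilon]$ given by $z_i=c_i\varepsilon$ becomes trivial over $k[\varepsilon]$. It is then trivial over $\O_k[\varepsilon]$, since the module of first order deformations of $A$ is torsion-free. So its extension class $(\varpi^rc_i\varepsilon)_i$ is zero, and all $c_i$ vanish. This proves the first point.

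\emph{The slices.} Let $a$ be a torsion point. Let $\mathbf A^a$ and $\mathbf A^0$ be the pull-backs of $\mathbf A$ to $R_a$ by $z_n\mapsto a$ and $z_n\mapsto0$. By the Serre--Tate theorem $\mathbf A^0=\mathbf A^\flat\times A_0$, and its level structure is represented by an isometry $\alpha^\flat\oplus\mathrm{id}$.

The extension classes of $\mathbf A^0$ and $\mathbf A^a$ become equal after multiplication by a power of $\varpi$. So the identity of the closed fibre lifts to a quasi-isogeny between their $p$-divisible groups, and hence to a quasi-isogeny $\mathbf A^0\to\mathbf A^a$ over $R_a$. By rigidity it respects the action of $E$ and the polarizations. It also respects the identifications of the prime-to-$v$ torsion with that of the constant family. It therefore pulls the level structure of $\mathbf A^a$ back to $(\alpha^\flat\oplus\mathrm{id})gK$ for some $g\in G(F_v)$.

The monodromy of $\mathbf A^0$ lies in $H(\A_f)$ and fixes the coset $gK$. So it lies in $K(g)$. Thus $(\mathbf A^\flat,\alpha^\flat K(g))$ defines a morphism $\Spec R_a[1/p]\to Y_{K(g)}$, whose composite with $j_g$ is the restriction of $f$.
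\end{proof}

\subsection{Proof of theorem \ref{integral}}

Choose a component $X^\circ$ on which $\omega(\xi,\mu)$ is non-zero. Take $k$ and $f$ as in proposition \ref{chart}, with $k$ so large that $\mu$ is $\Gamma_k$-equivariant. Let $\Phi\neq0$ be the series given by proposition \ref{local}. If $j_g^*\xi$ were negligible for all $g\in G(F_v)$, we would have $\Phi(a)\,da=0$ for every torsion point $a$ of $\LL$. This contradicts lemma \ref{torsion}. \qed

\subsection{Proof of theorem \ref{main}}

Let $\varphi\in\pi$ be non-zero, and choose a level $K$ that fixes it. Let $q$ split completely in $E$, and let $w\mid q$. After excluding finitely many $q$, we may assume that:
\begin{itemize}
\item $q\neq p$, and $K$ and $K\cap H(\A_f)$ are good levels;
\item their components at $w$ are $\GL_{n+1}(\Z_q)\supset\GL_n(\Z_q)$, in the standard position;
\item $\pi_w$ is generic.
\end{itemize}
Then $K(g)$ is good for all $g\in G(F_v)$, and every $\sigma\in\Sigma(\varphi)$ is unramified at $w$. By corollary \ref{conc}, $\pi$ is concentrated.

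It remains to prove the Zariski density, which implies the other assertions. Let $t'$ be a non-zero element of the spherical Hecke algebra of $\GL_n(\Q_q)$ over $\Qp$. We must find $\sigma\in\Sigma(\varphi)$ on which the eigenvalue of $t'$ is non-zero.

After enlarging $\Lambda$ and scaling $t'$ and $\varphi$, we may assume that $t'\in\He_n$, that $M(\pi)^\vee$ has a stable $\Lambda$-lattice $T$, and that $\xi_\varphi$ comes from a class $\xi\in H^n(X_K,T)$. The Hodge--Tate decomposition commutes with $G(\A_f)$, and $\pi$ is holomorphic. So there is an element $\mu\in M(\pi)\otimes C(n)$, invariant under an open subgroup of inertia, such that $\psi\mapsto\psi\otimes\mu$ embeds $\pi$ in $H^0(X_C,\Omega^n)$. After scaling, $\mu$ is a map $T\to\O_C(n)$.

Put $t=t'\delta_n$, and let $t_0$ be as in corollary \ref{kill}. Write
\[
t_0t=\sum_ib_i\,\mathbf 1_{h_i\GL_n(\Z_q)},\qquad b_i\in\Lambda,\quad h_i\in H(F_w).
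\]
Define
\[
K_1=K\cap\bigcap_ih_iKh_i^{-1},\qquad\xi_1=\sum_ib_i\,h_i\xi\in H^n(X_{K_1},T).
\]
The rational class of $\xi_1$ is $\xi_{t_0t\varphi}$. Since $\He_n$ is a domain, $t_0t\neq0$, and lemma \ref{free} gives $t_0t\varphi\neq0$. Hence $\omega(\xi_1,\mu)\neq0$. By theorem \ref{integral}, there is $g\in G(F_v)$ such that $j_g^*\xi_1$ is not negligible.

The element $g$ commutes with the $h_i$. So $j_g^*\xi_1$ is the pull-back to $Y_{K_1(g)}$ of
\[
t_0\,(t\,j_g^*\xi)\in H^n(Y_{K(g)},T).
\]
This last class is therefore not negligible. By corollary \ref{kill}, $t\,j_g^*\xi$ is not torsion. In other words,
\[
t\,j^*\xi_{g\varphi}\neq0\quad\text{in }H^n(Y,M(\pi)^\vee).
\]
Choose $\sigma$ such that this class has a non-zero $\sigma$-component in the decomposition (\ref{dec}) for $Y$. Then $\sigma$ occurs at the good level $K(g)$, and the eigenvalue of $t=t'\delta_n$ on $\sigma_w$ is non-zero. By corollary \ref{conc}, $\sigma$ is concentrated. The $\sigma$-component of $j^*\xi_{g\varphi}$ is $c_{\pi,\sigma}(g\varphi)$, and it is non-zero. So $\sigma\in\Sigma(\varphi)$, and $t'$ does not vanish on $\sigma_w$. \qed

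\begin{proof}[Proof of corollary \ref{cor}]
The first assertion follows from theorem \ref{main} and remark \ref{cycle}. For the two conditions, note that $\varphi\mapsto c_{\pi,\sigma}(g\varphi)$ commutes with $H(\A_f^v)$ when $g\in G(F_v)$. So the first condition holds for every $\sigma\in\Sigma(\varphi)$ if $\varphi$ is fixed by $K^v$.

For the second, let $w'$ be one of the given places. Every Bernstein component of $\GL_n(F_{w'})$ contains an irreducible generic representation. Such a representation is a quotient of the restriction of $\pi_{w'}$ to $\GL_n(F_{w'})$ \cite{JPS}. So this restriction has a non-zero direct summand in the prescribed component. Take for $\varphi$ a non-zero pure tensor whose factors at the given places lie in these summands. Then every $\sigma\in\Sigma(\varphi)$ lies in the prescribed components.
\end{proof}

\end{document}
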